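\documentclass[12pt,a4paper,oneside]{amsart}

\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}

\title[Cyclic quadrilaterals in rectifiable curves]{Every cyclic quadrilateral can be inscribed\\ in every blunt rectifiable curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every cyclic quadrilateral can be inscribed in every rectifiable Jordan curve that is blunt, meaning that it has no convex corners in a sense measured by area. Every isosceles trapezoid can be inscribed in every rectifiable Jordan curve, blunt or not.
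\end{abstract}

\maketitle

\section{Introduction}

We identify the plane with $\C$ and say that a quadrilateral $Q$ can be \emph{inscribed} in a Jordan curve if some map $z\mapsto u+vz$ with $v\ne0$ sends the four vertices of $Q$ to points of the curve.

How regular must a curve be in order to admit every \emph{cyclic} quadrilateral, that is, every convex quadrilateral with concyclic vertices? A.~Akopyan and S.~Avvakumov \cite{AA} proved that convex $C^1$-curves admit them all, and J.~Greene and A.~Lobb \cite{GLcyclic} removed the convexity assumption. We show that for a curve of finite length it is enough to exclude convex corners, in the following sense.

Let $\gamma\colon\R/\Z\to\C$ be a rectifiable Jordan curve, oriented counterclockwise. For $x\le y\le x+1$ let $S(x,y)$ be the signed area enclosed by the arc $\gamma([x,y])$ followed by the chord from $\gamma(y)$ to $\gamma(x)$. The \emph{sharpness} of $\gamma$ is
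\[
\sigma(\gamma)=\limsup_{\tau\to0+}\ \sup_x\ \frac{4S(x,x+\tau)}{|\gamma(x+\tau)-\gamma(x)|^2}\in[0,\infty].
\]
For a polygon with smallest interior angle $\alpha$ it equals $\cot(\alpha/2)$. We call $\gamma$ \emph{blunt} if $\sigma(\gamma)=0$. All $C^1$-curves are blunt. More generally, $\gamma$ is blunt if its interior is locally, up to rotation, the region above the graph of a concave function plus a $C^1$-function. Such a curve may have a dense set of corners.

\begin{theorem}\label{thm:blunt}
Every cyclic quadrilateral can be inscribed in every blunt rectifiable Jordan curve.
\end{theorem}

Some restriction on corners is unavoidable, since the only quadrilaterals that can be inscribed in all triangles are the isosceles trapezoids, among which we count the rectangles (I.~Pak, see \cite{Mat}). For these we need no restriction at all.

\begin{theorem}\label{thm:trap}
Let $\gamma$ be a rectifiable Jordan curve and let $Q$ be an isosceles trapezoid. Then $Q$, and every cyclic quadrilateral sufficiently close to $Q$, can be inscribed in $\gamma$.
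\end{theorem}

Between the two statements there is a quantitative one. If the diagonals of a cyclic quadrilateral $Q$ meet at $O$, define its \emph{skewness} by
\[
\kappa(Q)=\min_{XY}\frac{\bigl|\log(|OX|/|OY|)\bigr|}{\angle XOY},
\]
where $XY$ runs over the sides of $Q$. It vanishes exactly for isosceles trapezoids.

\begin{theorem}\label{thm:quant}
Let $Q$ be a cyclic quadrilateral and let $\gamma$ be a rectifiable Jordan curve of finite sharpness. If $\kappa(Q)\,\sigma(\gamma)<1$, then $Q$ can be inscribed in $\gamma$.
\end{theorem}

For example, a curve that is locally the graph of an $L$-Lipschitz function has $\sigma\le L$, so it admits every $Q$ with $\kappa(Q)<1/L$.

The problem for cyclic quadrilaterals goes back to V.~Makeev \cite{Mak}. Pak \cite{Pak} conjectured that isosceles trapezoids can be inscribed in all Jordan curves. B.~Matschke \cite{Mat} proved this for convex curves and, using \cite{GLcyclic}, for piecewise $C^1$-curves without cusps. For these two classes he also gave conditions on the angles at the corners under which a general cyclic quadrilateral can be inscribed. Recently A.~Barber \cite{Bar} treated curves that are locally Lipschitz graphs, for trapezoids whose diagonals meet at an angle below a bound depending on the area and the radius of the curve. Theorem~\ref{thm:trap} proves Pak's conjecture for all curves of finite length. Theorem~\ref{thm:quant} applies to many more curves than Matschke's angle conditions, but on convex curves it does not recover their full range.

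Pak's conjecture contains the Square Peg problem of Toeplitz and the Rectangular Peg problem, surveyed in \cite{MatSurvey}. Greene and Lobb solved the latter for smooth curves \cite{GLrect} and for rectifiable curves enclosing a large area \cite{GLfloer}. T.~Asano and Y.~Ike \cite{AI} solved it for all rectifiable curves and for a class of non-rectifiable ones, see also \cite{AI2}. For arbitrary Jordan curves both problems remain open, see \cite{GLmeasure}, and we do not treat non-rectifiable curves here.

Our proof uses several earlier ideas. The description of inscribed quadrilaterals as intersections of two Lagrangian tori in $\C^2$ is due to Greene and Lobb \cite{GLcyclic}. So are the ideas of controlling how holomorphic curves meet the plane of degenerate quadrilaterals, and of using the symplectic action to prevent a quadrilateral from shrinking to a point \cite{GLfloer}; both were carried over to trapezoids in \cite{Bar}. The formula for the action is a form of the area identity of R.~Karasev \cite{Kar} and T.~Tao \cite{Tao}. Deforming holomorphic discs and stretching them into long strips is a method of M.~Gromov \cite{Gro} and Y.-G.~Oh \cite{Oh}. What we add is a two-sided bound on the action. The lower bound comes from positivity of a Hamiltonian, as it does for rectangles in \cite{GLfloer,AI}. The upper bound comes from a single point at which the curve is differentiable. It takes the place of the monotonicity of the tori used in \cite{AI}, which holds only for rectangles.

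\section{The case of $C^\infty$-curves}

For a smooth curve we construct a long holomorphic strip whose two sides carry the two diagonals of $Q$. The passage to the limit is made in the next section.

We begin by normalizing $Q$. Put $O$ at $0$ and scale $Q$ so that the product of the two parts of each diagonal is $1$. Then each diagonal has endpoints of the form $p$ and $-1/\bar p$. Let $p_1$ be a vertex farthest from $0$. Opposite sides give the same value in the definition of $\kappa=\kappa(Q)$, so the minimum is attained on a side $p_1p_0$. Reflecting both $Q$ and the curve changes neither $\kappa$ nor $\sigma$. After doing so if necessary and rotating $Q$, we have
\[
p_j=p_*\exp\bigl((-1)^j(i-\kappa)\theta/2\bigr),\quad j=0,1,\qquad\text{where } 0<\theta<\pi,\quad p_*\ge1 .
\]

For $p\in\C\setminus\{0\}$ and $w=(u,v)\in\C^2$ put
\[
z_+=u+pv,\qquad z_-=u-v/\bar p,\qquad a=\frac1{1+|p|^2},\qquad b=1-a .
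\]
Then
\begin{equation}\label{eq:lin}
u=az_++bz_-,\quad v=a\bar p\,(z_+-z_-),\quad |v|^2=ab|z_+-z_-|^2,\quad |w|^2=a|z_+|^2+b|z_-|^2 .
\end{equation}
To inscribe $Q$ in $\gamma$ we need $w$ with $v\neq0$ such that $z_\pm\in\gamma$ both for $p=p_0$ and for $p=p_1$. We write $a_j,b_j,a_*$ for the weights at $p_j$ and $p_*$. Since $1/|p_1|\le|p_0|\le|p_1|$,
\begin{equation}\label{eq:weights}
a\ge a_1\quad\text{and}\quad b\ge a_1\qquad\text{whenever } |p_0|\le|p|\le|p_1| .
\end{equation}

For the rest of the section $\gamma$ is a regular counterclockwise $C^\infty$ Jordan curve with $\gamma(0)=0$, enclosing area $A$. Put $F(x)=\frac12\int_0^x\Im(\bar\gamma\,d\gamma)$. Then
\[
F(x+1)=F(x)+A,\qquad S(x,y)=F(y)-F(x)-\tfrac12\Im\bigl(\overline{\gamma(x)}\gamma(y)\bigr).
\]

Let $\Sigma$ be the strip $\{\zeta=s+it: 0\le t\le1\}$ together with its two ends $\pm\infty$. We identify it conformally with the closed unit disc, and smoothness at $\pm\infty$ refers to this identification. Fix once and for all a smooth non-decreasing function $\chi_0$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $R\ge3$ and $m\in[0,1]$ put $\chi(s)=m\,\chi_0(R+1+s)\chi_0(R+1-s)$, and define a smooth function $p$ on $\partial\Sigma$ by
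\[
p(s+ij)=p_*\exp\bigl((-1)^j(i-\kappa)\theta\chi(s)/2\bigr),\quad j=0,1,\qquad p(\pm\infty)=p_* .
\]
We are interested in $m=1$, when $p(s+ij)=p_j$ for $|s|\le R$. The other values of $m$ serve for a deformation.

A \emph{disc} is a smooth map $w=(u,v)\colon\Sigma\to\C^2$, holomorphic in the interior, such that on $\partial\Sigma$ the functions $z_\pm$, formed with this $p$, take values in $\gamma$. Their degrees as maps $\partial\Sigma\to\gamma$ are denoted by $d_\pm$. By \eqref{eq:lin} and the maximum principle, $|w|\le\max|\gamma|$. The \emph{energy} of a disc is
\[
E(s_1,s_2)=\int_{s_1}^{s_2}D(s)\,ds,\qquad\text{where }D(s)=\int_0^1|w'(s+it)|^2\,dt .
\]

A disc is \emph{marked} if $(d_+,d_-)=(1,0)$ and $w(+\infty)=0$. For a marked disc we write $z_\pm=\gamma(x_\pm)$, where $x_\pm$ are the continuous real functions on $\partial\Sigma\setminus\{+\infty\}$ with
\[
(x_+,x_-)(s+ij)\to(-j,0)\qquad\text{as }s\to+\infty .
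\]
Put $\tau=x_--x_+$ and $I=\{s+ij: -R-1\le s\le-R,\ j=0,1\}$.

\begin{theorem}\label{thm:smooth}
Let $m=1$, $R\ge3$, $0<\varepsilon<a_1A$ and $0<\rho<1$. Then there is a marked disc with $E(0,\infty)=\varepsilon$ and $\max_I\tau=\rho$.
\end{theorem}

\begin{lemma}\label{lem:zeros}
Every disc has $d_\pm\ge0$. If $(d_+,d_-)=(0,0)$ and $v$ has a zero, then $w$ is constant. If $(d_+,d_-)=(1,0)$, then $v$ has exactly one zero. In particular, a marked disc satisfies $0<\tau<1$ on $\partial\Sigma\setminus\{+\infty\}$.
\end{lemma}

\begin{proof}
If $v\equiv0$, then $u$ is holomorphic with boundary values in $\gamma$, and $d_+=d_-$ is its degree. This degree is non-negative, and it is zero only for constant $u$. So let $v\not\equiv0$.

The real line spanned by $\gamma(x)-\gamma(y)$, or by $\gamma'(x)$ when $x=y$, depends smoothly on $(x,y)\in(\R/\Z)^2$. It makes two half-turns along the diagonal, hence by symmetry one half-turn along each factor. The function $p$ has winding number $0$. So by \eqref{eq:lin} the boundary values of $v$ lie in a smooth field of real lines making $k=d_++d_-$ half-turns. Use the coordinate $\xi$ of the unit disc. After multiplying $v$ by the exponential of a suitable holomorphic function, we get a function $f$ with $f=\xi^k\bar f$ on the unit circle. Comparing Fourier coefficients shows that $k\ge0$ and that $f$ is a polynomial of formal degree $k$ whose zeros are symmetric with respect to the circle. Hence
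\[
2N_{\rm int}+N_\partial=d_++d_-,
\]
where $N_{\rm int}$ and $N_\partial$ count the interior and the boundary zeros of $v$ with multiplicity.

The difference of the parameters of $z_+$ and $z_-$ changes by $d_+-d_-$ along $\partial\Sigma$, and $v$ vanishes whenever this difference is an integer. Thus $N_\partial\ge|d_+-d_-|$, and the first three claims follow. For a marked disc the only zero of $v$ is $+\infty$, so $\tau$ runs from $1$ to $0$ without taking an integer value.
\end{proof}

Let $\lambda=\frac12\Im(\bar u\,du+\bar v\,dv)$. The \emph{action} of a marked disc at $s$ is
\begin{equation}\label{eq:action}
\A(s)=\sum_{j=0,1}(-1)^j\bigl(aF(x_+)+bF(x_-)\bigr)(s+ij)+\int_0^1\lambda\bigl(\partial_tw(s+it)\bigr)\,dt .
\end{equation}

\begin{lemma}\label{lem:action}
We have $\A(-\infty)=0$, $\A(+\infty)=a_*A$ and $\A'=D+\chi'H$, where
\[
H(s)=\frac\theta4\sum_{j=0,1}\bigl(|v|^2-4\kappa\,ab\,S(x_+,x_-)\bigr)(s+ij).
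\]
\end{lemma}

\begin{proof}
The values at $\pm\infty$ follow from the normalization of $x_\pm$. Put $\varphi=\arg p$, so that $v=\sqrt{ab}\,e^{-i\varphi}(z_+-z_-)$ on $\partial\Sigma$. Substituting this and $u=az_++bz_-$ into $\lambda$ gives, along $\partial\Sigma$,
\begin{align*}
w^*\lambda&=a\,dF(x_+)+b\,dF(x_-)-\tfrac12\Im(\bar z_+z_-)\,da-\tfrac12|v|^2d\varphi\\
&=d\bigl(aF(x_+)+bF(x_-)\bigr)+S(x_+,x_-)\,da-\tfrac12|v|^2d\varphi .
\end{align*}
On the line $t=j$ we have
\begin{equation}\label{eq:da}
da=(-1)^j\kappa\theta\,ab\,d\chi,\qquad d\varphi=(-1)^j\tfrac\theta2\,d\chi .
\end{equation}
Since $w^*d\lambda=|w'|^2ds\wedge dt$, Stokes' formula on $[s_1,s_2]\times[0,1]$ yields
\[
E(s_1,s_2)=\A(s_2)-\A(s_1)-\int_{s_1}^{s_2}\chi'H\,ds .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:compact}
Fix $R\ge3$ and $0<\varepsilon<a_1A$. Let $w_k$ be marked discs with parameters $m_k\to m$ and with $E(0,\infty)=\varepsilon$. Then a subsequence either converges smoothly on $\Sigma$ to a marked disc, or converges to $0$ uniformly on $\{s\le-1\}\cup\{-\infty\}$.
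\end{lemma}

\begin{proof}
The maps $w_k$ are uniformly bounded. Since $0<\tau<1$, so are the functions $H$, and Lemma~\ref{lem:action} bounds the total energies.

We use Gromov's compactness theorem in the form \cite[Theorem~1.1]{FZ}. It says that a bounded sequence of holomorphic discs of bounded energy, with boundaries on a compact totally real submanifold, has a subsequence converging to a tree of holomorphic discs and spheres. The convergence is smooth away from the bubble points and preserves the energy and the homology class. Choose $\mu_k$ on the unit circle with $\Re\mu_k=m_k$, and apply the theorem to the maps $\zeta\mapsto(\zeta,\mu_k,w_k(\zeta))\in\C^4$, viewing $\Sigma$ as the unit disc. Their boundaries lie on the totally real torus given by $\zeta\in\partial\Sigma$, $|\mu|=1$ and $z_\pm\in\gamma$, where $p(\zeta)$ is formed with $m=\Re\mu$.

There are no non-constant holomorphic spheres in $\C^4$. So one component of the limit is the graph of a disc $w$, and on each of the others, the bubbles, the first coordinate is a constant $\zeta_0\in\partial\Sigma$. On a bubble $p$ is constant, so $z_\pm$ are holomorphic. Their degrees are non-negative, and by \eqref{eq:lin} the energy of the bubble is $(ad_++bd_-)A$. The degrees of all components add up to $(1,0)$, and those of $w$ are non-negative by Lemma~\ref{lem:zeros}.

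If there are no bubbles, we get the first alternative. Otherwise there is exactly one non-constant bubble, it has degrees $(1,0)$, and $w$ has degrees $(0,0)$. By \eqref{eq:weights} the energy of the bubble is at least $a_1A>\varepsilon$, so $\zeta_0\notin\{s>0\}\cup\{+\infty\}$. Hence $w(+\infty)=0$, and $w\equiv0$ by Lemma~\ref{lem:zeros}. Since $E(0,\infty)$ does not tend to $0$, the point $\zeta_0$ lies on $\{s=0\}$. This gives the second alternative.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
For $m\in[0,1]$ and $\nu\in(0,1)$ let $M_{m,\nu}$ be the set of marked discs with $E(0,\infty)=\varepsilon$ and $\tau(-\infty)=\nu$. Lemma~\ref{lem:compact} has two consequences.
\begin{itemize}
\item The union of the sets $M_{m,\nu}$ over a compact set of parameters is compact, because in the second alternative $\tau(-\infty)$ can accumulate only at $0$ and $1$.
\item As $\nu\to0$ or $\nu\to1$, the function $\tau$ tends to $0$ or $1$ respectively, uniformly on $I$ and over $M_{1,\nu}$. Indeed, the first alternative is then excluded by Lemma~\ref{lem:zeros}. In the second one $\tau$ is close to an integer on the whole connected arc $\partial\Sigma\cap(\{s\le-1\}\cup\{-\infty\})$.
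\end{itemize}

We count $M_{m,\nu}$ modulo $2$. Consider the affine Hilbert space of pairs $(x_+,x_-)$ of real functions of Sobolev class $W^{2,2}$ on the circle $\partial\Sigma$, where $x_-$ is single-valued and $x_+$ gains $1$ around the circle. Formulas \eqref{eq:lin} with $z_\pm=\gamma(x_\pm)$ define a map $w\colon\partial\Sigma\to\C^2$. Let $\Psi_{m,\nu}(x_+,x_-)$ consist of the negative Fourier part of $w$ and of the four numbers
\[
x_+(+\infty),\qquad x_-(+\infty),\qquad \tau(-\infty)-\nu,\qquad E(0,\infty)-\varepsilon .
\]
Here the values at $+\infty$ are taken along $t=0$, and the energy is that of the holomorphic extension of the non-negative Fourier part. By boundary regularity the zero set of $\Psi_{m,\nu}$ is $M_{m,\nu}$.

The map $\Psi_{m,\nu}$ is smooth, also in $m$ and $\nu$. The linearization of its first component is a linear Riemann--Hilbert problem on the disc, of rank $2$ and Maslov index $2$. Such a problem is Fredholm, with index equal to the rank plus the Maslov index \cite[Theorem~C.1.10]{MS}. So $\Psi_{m,\nu}$ is Fredholm of index $0$. Fredholm maps are locally proper, so Smale's degree \cite{Sma} assigns a number modulo $2$ to any compact, relatively open part of the zero set. This number is constant in families in which that part stays compact and relatively open.

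Let $m=0$. Then $z_\pm$ are holomorphic on $\Sigma$, so $z_-\equiv0$ and $z_+$ is a conformal map onto the region bounded by $\gamma$. Its values at $\pm\infty$ are prescribed, which determines it up to the translations $\zeta\mapsto\zeta+c$. As $c$ varies, $E(0,\infty)$ runs over $(0,a_*A)$ with non-zero derivative. Hence $M_{0,\nu}$ is a single point. The linearized problem splits into two scalar problems of Maslov indices $2$ and $0$. Both are surjective, and their kernels are the infinitesimal M\"obius reparametrizations of $z_+$ and the motions of the constant $z_-$ along $\gamma$. The four scalar conditions are independent on this four-dimensional space. So the zero is regular, and the degree of $\Psi_{m,\nu}$ is $1$ for all $m$ and $\nu$.

Now let $m=1$. Take $\nu_0\in(0,1/2)$ so small that $\max_I\tau<\rho$ on $M_{1,\nu_0}$ and $\max_I\tau>\rho$ on $M_{1,1-\nu_0}$. Suppose that $\max_I\tau\neq\rho$ on all $M_{1,\nu}$. Then the discs with $\max_I\tau<\rho$ form a compact, relatively open part of the zero set over $[\nu_0,1-\nu_0]$. Its degree is $1$ at one end of this interval and $0$ at the other, a contradiction.
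\end{proof}

\section{Proofs of Theorems~\ref{thm:blunt}, \ref{thm:trap} and \ref{thm:quant}}

Now $\gamma$ is a rectifiable Jordan curve, parametrized counterclockwise with constant speed. The function $F$ and the area $A=F(1)>0$ are defined as before. The curve has a non-zero derivative at almost every point. After a shift of the parameter and a rigid motion, we may assume that $\gamma(0)=0$ and that $\gamma'(0)$ exists and is a positive real number.

\begin{lemma}\label{lem:approx}
For every $\eta>0$ there are $r_0>0$ and regular counterclockwise $C^\infty$ Jordan curves $\gamma_n$ with $\gamma_n(0)=0$ such that
\begin{enumerate}
\item[(i)] $\gamma_n\to\gamma$ uniformly, and $F_n\to F$ uniformly on bounded intervals;
\item[(ii)] if $|\gamma_n(x)|\le r_0$, then $\dist(x,\Z)<1/4$ and $|\Im\gamma_n(x)|\le\eta|\gamma_n(x)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K=\{|\Im z|<\eta\Re z\}$. Choose $0<x_0<1/4$ with $\gamma((0,x_0])\subset K$ and $\gamma([-x_0,0))\subset-K$. Let $r_0$ be half the distance from $0$ to $\gamma([x_0/2,1-x_0/2])$.

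By \cite[Theorem~2.2]{BG}, there are arbitrarily fine partitions of the parameter circle, containing $0$, for which the polygonal interpolation of $\gamma$ is a Jordan curve. The cones $\pm K$ are convex. So for a fine partition the part of the polygon with $|x|\le x_0/2$ lies in $K\cup(-K)\cup\{0\}$, while the rest stays outside the disc $|z|\le r_0$. Replace the vertex $0$ by a very short real segment centered at $0$, and round off all corners inside very small neighborhoods. This gives curves $\gamma_n\to\gamma$ of bounded length that satisfy (ii). The difference $F_n-F$ is bounded on $[0,1]$ by a constant times $\sup|\gamma_n-\gamma|$, as one sees on integrating by parts.
\end{proof}

In particular, $A_n\to A$, and $S_n(x,y)\to S(x,y)$ uniformly for $0\le y-x\le1$. The next lemma gives the only regularity of discs that survives in the limit. Its proof is postponed to Section~\ref{sec:osc}.

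\begin{lemma}\label{lem:osc}
For every $\omega>0$ there is $\varepsilon_0(\omega)>0$ with the following property. If $n$ is large enough and $w$ is a disc for $\gamma_n$ with $E(s-1,s+2)\le\varepsilon_0(\omega)$, then the image of $[s,s+1]\times[0,1]$ under $w$ has diameter at most $\omega$. The number $\varepsilon_0(\omega)$ depends only on $\omega$, on the curve $\gamma$ up to isometry, and on upper bounds for $p_*$ and $\kappa$.
\end{lemma}

Let us fix the constants. Put $\delta=(\pi-\theta)/2$. Suppose that at a point $s+ij\in\partial\Sigma$ both $z_+$ and $z_-$ are real. By \eqref{eq:lin}, $u$ is then real and $v^2=e^{-(-1)^ji\theta\chi}|v|^2$. Therefore
\[
(-1)^j\Im\bigl(e^{i(\pi-\delta+2\delta j)}(u^2+v^2)\bigr)=|u|^2\sin\delta+|v|^2\sin(\delta+\theta\chi)\ge|w|^2\sin\delta .
\]
By homogeneity and compactness there is $\eta>0$, depending only on $Q$, such that
\begin{equation}\label{eq:cone}
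(-1)^j\Im\bigl(e^{i(\pi-\delta+2\delta j)}(u^2+v^2)\bigr)\ge\tfrac12|w|^2\sin\delta
\qquad\text{whenever }|\Im z_\pm|\le\eta|z_\pm| .
\end{equation}
Take $r_0$ and $\gamma_n$ from Lemma~\ref{lem:approx} for this $\eta$. Put $r_1=r_0\sqrt{a_1}$, so that $|w|\le r_1$ implies $|z_\pm|\le r_0$ by \eqref{eq:lin} and \eqref{eq:weights}. Put $T=8/\sin\delta$ and fix $\varepsilon$ with
\[
0<\varepsilon<a_1A,\qquad\varepsilon\le\varepsilon_0\Bigl(\frac{r_1}{4(T+1)}\Bigr).
\]
Let $\rho\in(0,1)$; it will be chosen later. For large $n$ let $w_n$ be the marked disc for $\gamma_n$ given by Theorem~\ref{thm:smooth} with $R=n$, and let $\A_n$ be its action. We often omit the index $n$, and $o(1)$ refers to $n\to\infty$.

\begin{lemma}\label{lem:right}
We have $\A_n(0)\to a_1A-\varepsilon$.
\end{lemma}

\begin{proof}
Let $s_0\ge1$ be the smallest number such that $|w|\le r_1$ on $\{s\ge s_0\}$. Consider the holomorphic function
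\[
G(\zeta)=e^{i(\pi-\delta)+2\delta(\zeta-s_0)}(u^2+v^2).
\]
The map $w$ is smooth at $+\infty$ and vanishes there, so $|w|=O(e^{-\pi s})$ and $G$ decays exponentially. Cauchy's theorem gives
\[
\sum_{j=0,1}(-1)^j\int_{s_0}^\infty G(s+ij)\,ds=i\int_0^1G(s_0+it)\,dt .
\]
Take imaginary parts. By Lemma~\ref{lem:approx}(ii), inequality \eqref{eq:cone} applies for $s\ge s_0$, and we get
\begin{equation}\label{eq:decay}
\sum_{j=0,1}\int_{s_0}^\infty e^{2\delta(s-s_0)}|w(s+ij)|^2\,ds\le\frac{2r_1^2}{\sin\delta}=\frac{Tr_1^2}4 .
\end{equation}

Suppose that $s_0>1$. Then $|w|=r_1$ at some point with $s=s_0$, while \eqref{eq:decay} gives $|w(s)|\le r_1/2$ for some $s\in[s_0,s_0+T]$. But $E(0,\infty)=\varepsilon$, so by Lemma~\ref{lem:osc} the image of $[s_0,s_0+T]\times[0,1]$ has diameter at most $r_1/4$. This is a contradiction, and hence $s_0=1$.

By Lemma~\ref{lem:approx}(ii) and continuity, for $s\ge1$ the functions $x_\pm$ stay within $1/4$ of their limits at $+\infty$. By \eqref{eq:decay}, $\int_n^{n+1}|w(s+ij)|^2ds\to0$. Since $\gamma_n\to\gamma$ and $\gamma$ is injective, $(x_+,x_-)(n+s+ij)$ tends to $(-j,0)$ in measure on $0\le s\le1$. We have $S(0,0)=0$ and $S(-1,0)=A$. So bounded convergence and \eqref{eq:da} give
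\[
\int_n^{n+1}\chi'H\,ds=-\kappa\theta A\int_n^{n+1}(ab)(s+i)\,\chi'(s)\,ds+o(1)=(a_*-a_1)A+o(1).
\]
Finally, Lemma~\ref{lem:action} gives $\A_n(0)=a_*A_n-\varepsilon-\int_n^{n+1}\chi'H\,ds$.
\end{proof}

\begin{lemma}\label{lem:neck}
If $\liminf\A_n(1-n)>0$, then $Q$ can be inscribed in $\gamma$.
\end{lemma}

\begin{proof}
On $[1-n,0]$ we have $\A_n'=D\ge0$, and by Lemma~\ref{lem:right} the integral of $D$ over this interval is bounded. So there are $s_n\in[1-n,0]$ with $D(s_n)\to0$. After passing to a subsequence,
\[
\A_n(s_n)\to\alpha,\qquad\text{where }0<\alpha<a_1A .
\]
The length of the path $t\mapsto w_n(s_n+it)$ is at most $\sqrt{D(s_n)}$. So we may assume that these paths converge to a point $(u,v)$, and the integral in \eqref{eq:action} tends to $0$.

Adding the same integer to $x_+(s_n+ij)$ and $x_-(s_n+ij)$ changes \eqref{eq:action} by a multiple of $A_n$. After such shifts we may assume that these numbers converge to some $x^j_+$ and $x^j_-$, with $\tau_j=x^j_--x^j_+\in[0,1]$. Then
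\[
u+p_jv=\gamma(x^j_+),\qquad u-v/\bar p_j=\gamma(x^j_-),\qquad
\alpha\equiv\sum_{j=0,1}(-1)^j\bigl(a_jF(x^j_+)+b_jF(x^j_-)\bigr)\pmod A .
\]
It remains to show that $v\ne0$.

If $v=0$, then the four numbers $x^j_\pm$ are congruent modulo $1$. Hence $\tau_j\in\{0,1\}$ and $\alpha/A\equiv b_0\tau_0-b_1\tau_1\pmod 1$. So $\alpha/A$ is congruent to one of
\[
1,\qquad b_0,\qquad a_1,\qquad a_1+b_0 .
\]
By \eqref{eq:weights}, $a_1\le b_0$ and $a_1+b_0\le a_0+b_0=1$. Thus all four numbers lie in $[a_1,1]$, which contradicts $0<\alpha/A<a_1$.
\end{proof}

To check the hypothesis of Lemma~\ref{lem:neck} we use the identity
\begin{equation}\label{eq:left}
\A_n(1-n)=E(-\infty,1-n)+\int_{-n-1}^{-n}\chi'H\,ds ,
\end{equation}
in which $\chi'\ge0$ has integral $1$, and the following estimate.

\begin{lemma}\label{lem:left}
Let $c>0$ and $\ell=a_1\min_x|\gamma(x+\rho)-\gamma(x)|$. For large $n$,
\[
E(-\infty,1-n)+\frac{c\theta}4\int_{-n-1}^{-n}\chi'(s)|v(s)|^2\,ds\ \ge\ c_0:=\min\Bigl(\varepsilon_0(\ell/3),\ \frac{c\theta\ell^2}{16}\Bigr)>0 .
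\]
\end{lemma}

\begin{proof}
At a point of $I$ where $\tau=\rho$ we have $|v|\ge\ell-o(1)$, by \eqref{eq:lin} and \eqref{eq:weights}. If $E(-\infty,1-n)\le\varepsilon_0(\ell/3)$, then Lemma~\ref{lem:osc} gives $|v|\ge\ell/2$ on all of $I$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:quant} and \ref{thm:blunt}]
Choose $\sigma'>\sigma(\gamma)$ with $c=1-\kappa\sigma'>0$. Choose $\rho\in(0,1)$ so that
\[
4S(x,y)\le\sigma'|\gamma(y)-\gamma(x)|^2\qquad\text{for }0\le y-x\le\rho .
\]
On $I$ we have $0<\tau\le\rho$, and therefore $4ab\,S_n(x_+,x_-)\le\sigma'|v|^2+o(1)$ uniformly. So $H(s)\ge\frac{c\theta}4|v(s)|^2-o(1)$ on $[-n-1,-n]$. By \eqref{eq:left} and Lemma~\ref{lem:left}, $\liminf\A_n(1-n)\ge c_0>0$, and Lemma~\ref{lem:neck} inscribes $Q$. Theorem~\ref{thm:blunt} is the case $\sigma(\gamma)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trap}]
Apply the construction to a cyclic quadrilateral $Q'$ equal or close to $Q$, with $\rho=1/2$ and $c=1$. Let $M$ be the maximum of $|S(x,y)|$ for $0\le y-x\le1$. Since $ab\le1/4$, we have $H(s)\ge\frac\theta4|v(s)|^2-\frac\theta2\kappa M-o(1)$. Thus \eqref{eq:left} and Lemma~\ref{lem:left} give
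\[
\liminf\A_n(1-n)\ge c_0-\frac\pi2\,\kappa(Q')M .
\]
For $Q'$ near $Q$ the numbers $p_*$ and $\kappa(Q')$ are bounded, and $\theta$ and $a_1$ are bounded away from $0$. So $c_0$ is bounded below by a positive constant. The skewness is continuous and $\kappa(Q)=0$. Hence the right-hand side is positive for $Q'=Q$ and for all $Q'$ close enough to $Q$, and Lemma~\ref{lem:neck} applies.
\end{proof}

\section{Proof of Lemma~\ref{lem:osc}}\label{sec:osc}

We write $C$ for constants that depend only on the diameter of $\gamma$ and on upper bounds for $p_*$ and $\kappa$. Let $r>0$ be small, let $n$ be so large that $\sup|\gamma_n-\gamma|\le r$ and $A_n\ge A/2$, and suppose that $E(s-1,s+2)\le r^4$. We show that the diameter of $w([s,s+1]\times[0,1])$ is bounded by a quantity that tends to $0$ with $r$.

At the points of this rectangle with $r/4\le t\le1-r/4$, the mean value inequality gives $|w'|\le Cr$. So it is enough to bound the oscillation of $w$ on a half-disc of radius $r/2$ centered at a point of the rectangle on one of the lines $t=j$.

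Extend $p$ from this line to a function independent of $t$. Then $z_\pm$ are defined on the concentric half-disc of radius $r$. By \eqref{eq:lin}, $w$ is a linear combination of $z_\pm$ whose coefficients are bounded together with their derivatives. So it suffices to bound the oscillation of $f$, where $f$ is $z_+$ or $z_-$. Since $w$ is holomorphic and bounded, on the half-disc of radius $r$ we have
\[
|\bar\partial f|\le C,\qquad\int|\nabla f|^2\le Cr^2 .
\]

Integrating in polar coordinates, we find a concentric half-disc $U$, of radius between $r/2$ and $r$, such that $f$ maps its semicircle to a curve of length at most $Cr$. The ends of this curve lie on $\gamma_n$. Since $\gamma$ is injective and $\sup|\gamma_n-\gamma|\le r$, they are joined by an arc of $\gamma_n$ whose diameter is bounded by a quantity that depends only on $\gamma$, $C$ and $r$, and tends to $0$ with $r$. Let $B$ be the smallest closed round disc containing this arc and the image of the semicircle. Its radius also tends to $0$ with $r$.

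The function $f$ maps the straight part of $\partial U$ to $\gamma_n$. So the loop $f|_{\partial U}$ is the sum of a loop in $B$ and a loop in $\gamma_n$. Hence, over points outside $B\cup\gamma_n$, the degree of $f|_U$ equals some integer $k$ in the interior of $\gamma_n$ and equals $0$ in the exterior. Denoting area by $|\cdot|$, we get
\[
|k|\,(A_n-|B|)\le\int_U|\operatorname{Jac}f|\le Cr^2 .
\]
So $k=0$ when $r$ is small.

We finish with the truncation argument of De Giorgi and Stampacchia. Put $g=\dist(f,B)$, and for $h\ge0$ put $U_h=\{\zeta\in U:g(\zeta)>h\}$. The degree of $f|_U$ vanishes almost everywhere outside $B$. So $\operatorname{Jac}f=|\partial f|^2-|\bar\partial f|^2$ has integral $0$ over $U_h$, and
\[
\int_{U_h}|\nabla f|^2=4\int_{U_h}|\bar\partial f|^2\le C|U_h| .
\]
The Lipschitz function $\psi=\max(g-h,0)$ vanishes on the semicircle. Reflecting it across the straight part of $\partial U$, we can apply the Sobolev inequality $\|\psi\|_{L^2}\le C\|\nabla\psi\|_{L^1}$. Together with the Cauchy--Schwarz inequality it gives
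\[
J(h):=\int_U\max(g-h,0)\le C|U_h|^{1/2}\int_{U_h}|\nabla f|\le C|U_h|^{3/2}.
\]
In particular, $J(0)\le Cr^3$. The function $J$ is Lipschitz and $J'(h)=-|U_h|$ almost everywhere, so $(J^{1/3})'\le-1/C$ as long as $J>0$. Therefore $J(h)=0$ for $h\ge Cr$. This means that $f(U)$ lies within distance $Cr$ of $B$, and the lemma follows. \qed

\begin{remark}
The sharpness of $\gamma$ enters only in the lower bound for \eqref{eq:left}. Lemma~\ref{lem:right} holds for every cyclic quadrilateral and every rectifiable curve. We do not claim that the condition $\kappa\sigma<1$ is optimal.
\end{remark}

\end{document}
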